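# Bose–Einstein condensation for the trapped complex $\Phi^4_3$ model: sharp threshold and condensate profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complex $\Phi^4_3$ measure in a confining potential, in the limit where the trap opens. For every coupling constant and every chemical potential, the rescaled one-body density matrix converges in operator norm to the operator of rank at most one predicted by the local density approximation. The rescaled field converges to a deterministic profile multiplied by a single uniform phase. In particular, condensation occurs exactly when the chemical potential at the bottom of the trap exceeds the critical value of the homogeneous model. The proof rests on an inequality, uniform in the ultraviolet cutoff, which shows that twisting the phase lowers the density.

## 1. Introduction

### 1.1. Motivation and main result

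A trapped Bose gas at positive temperature is commonly modelled by the stochastic Gross–Pitaevskii equation. In dimension three, its equilibrium is formally the complex $\Phi^4_3$ measure

$$
d\nu_\alpha\propto\exp\Big(-\int_{\mathbb R^3}\bar\phi H_\alpha\phi-\mu|\phi|^2+\tfrac\lambda2|\phi|^4-\infty\cdot|\phi|^2\Big)d\phi,\qquad H_\alpha=-\Delta+\alpha^2|x|^2 .\tag{1.1}
$$

Deya, Fukuizumi and Thomann [DFT] study a real, parabolic version of the equation. They prove global well-posedness and construct an invariant measure, which is unique when $\lambda$ is small or, equivalently, when $\alpha$ is large. The phenomenon that motivates the model, Bose–Einstein condensation, belongs to the opposite regime. It is a phase transition, and it appears only in the thermodynamic limit $\alpha\to0$. We determine this limit for all $\lambda>0$ and $\mu\in\mathbb R$.

We first define the model. Let $\varepsilon$ be a negative power of $2$, and write $\int=\varepsilon^3\sum$ on $\varepsilon\mathbb Z^3$. Set

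$$
\mathsf C=(1-\Delta_\varepsilon)^{-1}(0,\cdot),\qquad a_\varepsilon=-2\lambda \mathsf C(0)+2\lambda^2\int \mathsf C^3 .
$$

Let $u:\varepsilon\mathbb Z^3\to\mathbb R$ be a local chemical potential, bounded above. For a finite set $\Lambda$, consider the probability measure on $\mathbb C^\Lambda$ proportional to

$$
\exp\Big(-\int_\Lambda\bar\phi(-\Delta_\varepsilon+a_\varepsilon-u)\phi+\tfrac\lambda2|\phi|^4\Big)d\phi,\qquad\phi=0\text{ outside }\Lambda .\tag{1.2}
$$

Its moments increase with $\Lambda$. We denote its limit as $\Lambda\uparrow\varepsilon\mathbb Z^3$ by $\langle\cdot\rangle_u$, and we set $G_u(x,y)=\langle\phi_x\bar\phi_y\rangle_u$.

By Helly's theorem, we can fix a sequence $\varepsilon\to0$ along which $G_\mu(0,ne_1)$ converges for all constants $\mu\in\mathbb R$ and all integers $n\ge1$. All limits in $\varepsilon$ are taken along this sequence. The order parameter and the critical point of the homogeneous model are

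$$
m(\mu)^2=\lim_{n\to\infty}\lim_{\varepsilon\to0}G_\mu(0,ne_1),\qquad\mu_c=\sup\{\mu:m(\mu)=0\}.
$$

Let $V:\mathbb R^3\to\mathbb R$ be continuous, of at most polynomial growth, with $V\to+\infty$ at infinity. Assume that the sets $\{V<s\}$ are connected and that the sets $\{V=s\}$ are Lebesgue-null. The harmonic case (1.1) is $V=|x|^2$.

The states with $u=\mu-V(\alpha\,\cdot)$ are tight in $\mathscr S'$ as $\varepsilon\to0$. We let $\nu_\alpha$ be any limit point. Define the rescaled field $\Phi_\alpha$, its covariance operator $\gamma_\alpha$ on $L^2(\mathbb R^3)$, and the profile $\psi$ by

$$
\Phi_\alpha(x)=\phi(x/\alpha),\qquad(f,\gamma_\alpha f)=\mathbb E_{\nu_\alpha}|\Phi_\alpha(f)|^2,\qquad\psi(x)=m(\mu-V(x)).
$$

**Theorem 1.1.** *For every $\lambda>0$, the following assertions hold.*

*(i) The function $m$ is finite, and $-\infty<\mu_c<+\infty$.*

*(ii) For every $\mu\in\mathbb R$,*
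$$\lim_{\alpha\to0}\big\|\gamma_\alpha-|\psi\rangle\langle\psi|\big\|_{L^2\to L^2}=0 .$$

*(iii) For every $\mu\in\mathbb R$, the field $\Phi_\alpha$ converges as $\alpha\to0$, in finite-dimensional distributions, to $e^{i\Theta}\psi$, where $\Theta$ is uniform on $[0,2\pi)$.*

**Remark 1.2.** The one-body density matrix of $\nu_\alpha$ is unitarily equivalent to $\alpha^{-3}\gamma_\alpha$. Its norm is therefore $\alpha^{-3}(\int\psi^2+o(1))$, and it is $o(\alpha^{-3})$ on the orthogonal complement of one mode. Thus there is condensation in the sense of Penrose and Onsager if and only if $\mu>\mu_c+\min V$, and the condensate is never fragmented. In a harmonic trap it fills the ball of radius $\sqrt{\mu-\mu_c}/\alpha$. Testing with a linear function also shows that, in this regime, the spectral gap of the gradient Dirichlet form of $\nu_\alpha$ is $O(\alpha^3)$.

**Remark 1.3.** The theorem concerns the equilibrium measure. We do not construct the complex dynamics, and our counterterm is constant in space, unlike that of [DFT]. We make no claim about the continuity of $m$ at $\mu_c$.

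Let us compare with earlier work. Symmetry breaking for the homogeneous multicomponent $\Phi^4_3$ model is due to Fröhlich, Simon and Spencer [FSS]. Their infrared bound needs translation invariance, which a trap destroys. Proofs that dispense with it, such as [KK, GS, DG], work on a fixed lattice and at sufficiently low temperature. Results valid throughout the ordered phase are known for real-valued lattice spins [Bo, GKPPS], where the symmetry is discrete.

For the quantum gas, condensation in a trap is known in Gross–Pitaevskii scalings [LS, DSY]. A recent preprint [OA] treats the homogeneous dilute hard-sphere gas at low temperature. Classical fields arise from the quantum gas near its critical point [LNR, NZZ], and physicists combine the $\Phi^4_3$ model with the local density approximation to locate the transition in a trap [AT]. To our knowledge, condensation for (1.1) had not been proved for any $\lambda>0$.

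The proof has four steps.

(i) We compare two states, one dominated by the other. The gradient of the ratio of their two-point functions is bounded by the square root of their difference at nearby points. This is a quantitative form of the uniqueness arguments of Lebowitz [Le] and of Messager, Miracle-Solé and Pfister [MMP].

(ii) We bound that difference by the difference of the densities, uniformly in $\varepsilon$. The argument conditions on a cluster, as in Aizenman's work on random currents [Ai], and modifies configurations locally, in the spirit of [AG].

(iii) It follows that a phase fluctuation on a scale $\ell$ changes the density by roughly $\ell^{-2}$. For most chemical potentials, a bounded perturbation can change it only by roughly $\ell^{-3}$. Hence order on scale $\ell$ implies order on scale $2\ell$, with summable losses.

(iv) This gives the lower bound in the trap. The same comparison gives the matching upper bound.

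### 1.2. Organization of the paper

Section 2 collects correlation inequalities and ultraviolet bounds. Section 3 contains steps (i) and (ii), and Section 4 contains step (iii). Theorem 1.1 is proved in Section 5. The appendix proves two estimates on the torus.

## 2. Setting

We fix $\lambda>0$ and an upper bound $\bar\mu\ge1$ for the potentials. The constants $c,C$ depend only on $\lambda$ and $\bar\mu$ (and on the trap in Section 5). *Every statement is made for all $\varepsilon$ small enough in terms of the other parameters.* Identities are derived in finite volume and then passed to the limit.

Cubes are half-open, with dyadic corners. The symbol $\operatorname{av}$ denotes an average, and $\phi_B=\operatorname{av}_B\phi$. We write $|x|_\varepsilon=\max(|x|,\varepsilon)$ and $g(x)=1+1/|x|_\varepsilon$.

### 2.1. Correlation inequalities

In (G) and (L), the measure (1.2) may carry an extra factor $\exp\iint K(x,y)\phi_x\bar\phi_y$ with $K$ Hermitian. Both inequalities also hold for plane rotators on any finite graph.

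**(G) Ginibre's inequalities** [Gi, MMP]. Suppose that $u'\le u$, $|K'|\le K$ and $\Lambda'\subset\Lambda$. Then $|\langle P\rangle'|\le\langle P\rangle$ for every monomial $P$ in $\phi,\bar\phi$. For $K\ge0$, real parts of monomials are nonnegatively correlated.

**(L) The Gaussian inequality** [BFSp]. For $K\ge0$,
$$\langle\phi_{x_1}\cdots\phi_{x_n}\bar\phi_{y_1}\cdots\bar\phi_{y_n}\rangle\le\sum_{\pi\in\mathfrak S_n}\prod_iG(x_i,y_{\pi(i)}).$$
In particular, if the couplings increase at rate $\dot K\ge0$, then $0\le\dot G\le G\dot KG$.

**(R) The reflection inequality** [MM]. Let $\vartheta$ be a lattice reflection in an axis plane or a diagonal plane, and suppose that $u\circ\vartheta=u$. If $x,y$ lie on the same side of the plane, then $G_u(x,y)\ge G_u(x,\vartheta y)$. For two components, put $s=\phi+\phi\circ\vartheta$ and $t=\phi-\phi\circ\vartheta$. The fields $\operatorname{Re}s,\operatorname{Re}t,\operatorname{Im}s,-\operatorname{Im}t$ form a ferromagnet, and Griffiths' first inequality gives the claim.

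Five reflections lead from $y$ to $y'$ whenever $|y|_1\le|y'|_\infty$: two diagonal ones bring $y$ to an axis, and three axial ones move it outwards. Hence $G_\mu(0,y)\ge G_\mu(0,y')$. In particular the limit defining $m$ exists, and for $p=1,2$ the bound of Proposition 2.2 below gives

$$
\lim_{\ell\to\infty}\limsup_{\varepsilon\to0}\big|\operatorname{av}_{Q\times Q}G_\mu^p-m(\mu)^{2p}\big|=0,\qquad Q\text{ a cube of side }\ell .\tag{2.1}
$$

We also use the random walk representation [BFSp]. Let $X$ be the walk generated by $\Delta_\varepsilon$ and killed outside $\Lambda$. Let $L$ be its occupation density at time $T$, and let $\delta_y=\varepsilon^{-3}\mathbf 1_y$. Then

$$
G_u(x,y)=\int_0^\infty\! E_x\big[\delta_y(X_T)e^{\int(u-a_\varepsilon)L}z_u(L)\big]dT,\qquad z_u(L)=e^{-\frac\lambda2\int L^2}\big\langle e^{-\lambda\int L|\phi|^2}\big\rangle_u .\tag{2.2}
$$

By (G), $z_u(L)$ decreases in $u$. Moreover
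$$z_u(L+L')=z_u(L)\,z_{u-\lambda L}(L')\,e^{-\lambda\int LL'}.$$
So, after an initial piece with occupation density $L$, the walk continues as the walk of the potential $u-\lambda L$. For $u'\le u$, insert $e^{\int(u-u')L}=1+\int_0^T(u-u')(X_t)e^{\int_t^T(u-u')(X_s)ds}dt$ and split the walk at time $t$. This gives the Simon–Lieb type bound

$$
G_u\le G_{u'}+G_{u'}(u-u')G_u .\tag{2.3}
$$

Splitting instead at the exit time from a large box shows that, at fixed $\varepsilon$, periodic and Dirichlet limits agree whenever $G_u(x,\cdot)$ decays exponentially.

### 2.2. Ultraviolet bounds

Write $S_M=G_{-M^2}$. Brydges, Fröhlich and Sokal [BFS] treat one and two components at unit mass and small coupling. They show, uniformly in $\varepsilon$, that the two-point function differs from the free one by $O(\lambda^2)$ in $L^1\cap L^\infty$, and that the mass gap is close to $1$. By scaling, large $M$ corresponds to a coupling of order $\lambda/M$. With (R) and the log-convexity of $S_M$ along an axis, which comes from reflection positivity, this gives the following statement.

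**Proposition 2.1** ([BFS]). *There is $M_0\geq 2$ such that, for $M\ge M_0-1$,*

$$
S_M\le Ch,\quad h(x):=\frac{e^{-c_1M|x|}}{|x|_\varepsilon},\qquad S_M(x)\ge\frac c{|x|_\varepsilon}\ \text{ for }|x|\le\frac1M,\tag{2.4}
$$

$$
|S_M(0)-\mathsf C(0)|\le CM,\qquad\int S_M^3\le\int\mathsf C^3+C .\tag{2.5}
$$

*Moreover $\inf_{|x|\le r}S_M(x)\ge c(r,M)>0$ for every $r$. The same bounds hold on all tori $\mathbb T$ that are large enough in terms of $\varepsilon$ and $M$.*

The next result is proved in the appendix.

**Proposition 2.2.** *(i) For every $u\le\bar\mu$ we have $G_u(x,y)\le Cg(x-y)$, on $\varepsilon\mathbb Z^3$ and on all large tori.*

*(ii) There is $\mu_1$ such that $\operatorname{av}_{\mathbb T\times\mathbb T}G^{\mathbb T}_{\mu_1}>1$ for all small $\varepsilon$ and all large tori $\mathbb T$.*

With (L), item (i) gives the tightness claimed in the introduction and the uniform integrability of all moments. With (2.3), it gives, in any volume,

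$$
0\le G_u(w,w)-S_M(w,w)\le CM\qquad\text{if }-M^2\le u\le\bar\mu .\tag{2.6}
$$

A potential is *admissible* if $-M_0^2\le u\le\bar\mu$. Let $f,f'$ be finitely supported probability densities bounded by $1$, and put $U=\phi(f)\overline{\phi(f')}$.

**Lemma 2.3.** *There is $t_0>0$ such that $\langle e^{2t_0|U|}\rangle_u\le C$ for every $u\le\bar\mu$, and such that the following holds. Let $0\le t\le t_0$, and let $\omega\ge0$ satisfy $\sup g*\omega\le t_0$. Then the two-point function $G^\omega$ of $\langle\cdot\rangle_{u+\omega}$ tilted by $e^{t\operatorname{Re}U}$ satisfies*
$$G^\omega\le Cg,\qquad G^\omega(w,w)\le G_u(w,w)+C+C(g^2*\omega)(w).$$

*Proof.* The first claim follows from (L). Now multiply $\omega$ and $t$ by $s\in[0,1]$, and let $q(s)=\sup G_s/g$. We have
$$g(x-w)g(w-y)\le2g(x-y)\big(g(x-w)+g(w-y)\big)$$
and $g*f,\,g*f'\le C$. Hence (L) gives $q'\le Ct_0q^2$, so $q$ stays bounded if $t_0$ is small. Integrating $\dot G\le G\dot KG$ gives the last bound. ∎

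## 3. An a priori bound on the difference of two states

### 3.1. Main result

Let $u'\le u$ be admissible, let $t\in\{0,t_0\}$, and let $\zeta\in\mathbb C$ with $|\zeta|\le1$. Denote by $\langle\cdot\rangle$ the state $\langle\cdot\rangle_u$ tilted by $e^{t\operatorname{Re}U}$, and by $\langle\cdot\rangle'$ the state $\langle\cdot\rangle_{u'}$ tilted by $e^{t\operatorname{Re}(\zeta U)}$. Their two-point functions satisfy $|G'|\le G\le Cg$. We set
$$D=G-\operatorname{Re}G'\ge0 .$$

**Theorem 3.1.** *Let $Q$ be a cube of integer side $\ell$, and suppose that $G\ge\kappa$ on $Q\times Q$, where $0<\kappa\le1$. For every large enough $M\in2^{\mathbb N}$,*

$$
\operatorname{av}_{Q\times Q}D\le C\kappa^{-1}M^{3/2}\,\ell\,\Big(\operatorname{av}_{z\in Q}D(z,z)+e^{-cM}\Big)^{1/2}+C\ell^{-3}.
$$

The threshold for $M$ depends only on $\lambda$ and $\bar\mu$. In Sections 3.2–3.4 we work in a large finite set $\Lambda$, with $M\ge2M_0$.

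### 3.2. Reformulation in terms of rotators

Replace each site $x$ by a block of $N$ angles $\theta_i$, $i\in x$, and put
$$\phi_x=\sigma N^{-3/4}\sum_{i\in x}e^{i\theta_i},\qquad\sigma^4=(2\lambda\varepsilon^3)^{-1}.$$
Write the quadratic part of the weight as $\exp\sum A_{xy}\phi_x\bar\phi_y$. Give the angles the weight $\exp\sum_{i\ne j}J_{ij}e^{i(\theta_i-\theta_j)}$, where
$$J_{ij}=N^{-1}\mathbf 1_{x=y}+\sigma^2N^{-3/2}A_{xy}\qquad(i\in x,\ j\in y).$$
As $N\to\infty$, the law of $\phi$ converges to the lattice measure, together with expectations of polynomials times exponentials of quadratic forms [SG, DN]. Rotators in one block are exchangeable. Hence, for distinct $i\in x$ and $j\in y$,

$$
G(i,j):=\langle e^{i(\theta_i-\theta_j)}\rangle=\sigma^{-2}N^{-1/2}\big(G(x,y)+o(1)\big),\tag{3.1}
$$

and likewise for $G'$.

We write the couplings of both states as sums of three parts:

- the couplings $J^0\ge0$ of the potential $-M^2$;
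- the mass couplings, coming from $\beta=u+M^2$ and $\beta'=u'+M^2$;
- the couplings coming from the tilt.

Let $\theta,\theta'$ be independent samples of the two states, with joint expectation $\mathbb E$ and partition functions $Z,Z'$. Following [Gi, MMP], substitute $\theta=a-b$ and $\theta'=a+b$. Write $a_{ij}=a_i-a_j$. For a pair $e=ij$,
$$
\begin{aligned}
J\cos\theta_e+J'\cos(\theta'_e-\tau)={}&(J+J')\cos(a_e-\tfrac\tau2)\cos(b_e-\tfrac\tau2)\\&+(J-J')\sin(a_e-\tfrac\tau2)\sin(b_e-\tfrac\tau2).
\end{aligned}
$$
Apply this to each of the three parts. The joint weight becomes $\exp\sum_ew_eF_e(a)F_e(b)$, where the sum runs over labelled edges, $w_e\ge0$ and $F_e$ is real. Expanding the exponential gives

$$
\mathbb E[F(a)H(b)]=\frac1{ZZ'}\sum_nc(n)[F]_n[H]_n,\qquad c(n)=\prod_e\frac{w_e^{n_e}}{n_e!},\quad[F]_n=\int F\prod_eF_e^{n_e}\,da .\tag{3.2}
$$

In particular,

$$
D(i,j):=G(i,j)-\operatorname{Re}G'(i,j)=2\,\mathbb E[\sin a_{ij}\sin b_{ij}]=\frac2{ZZ'}\sum_nc(n)[\sin a_{ij}]_n^2 .\tag{3.3}
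$$

The edges coming from $J^0$ have $F_e=\cos a_e$ and $w_e=4J^0_e$. We call them *plain*, and we call all other edges *marked*. Among the marked edges, each pair in a block $y$ carries a *mass edge*, with
$$F_e=\cos a_e,\qquad w_e=2\sigma^2N^{-3/2}\varepsilon^3(\beta+\beta')(y).$$

### 3.3. A priori estimate on the increments

**Lemma 3.2.** *For all sites $y,z$ and every function $p\ge0$,*
$$
\Big|\int p(x)\big(G(x,y)G'(x,z)-G(x,z)G'(x,y)\big)dx\Big|^2\le4D(y,z)\iint p(x)p(x')G(x,y)G(x',z)G(x,x') .
$$

*Proof.* Fix distinct rotators $k\in y$ and $l\in z$. For every other rotator $i$,
$$G(i,k)G'(i,l)-G(i,l)G'(i,k)=2\sqrt{-1}\;\mathbb E\big[\sin a_{kl}\;e^{\sqrt{-1}(2b_i-b_k-b_l)}\big].$$
Put $p_i=\varepsilon^3p(x)$ for $i\in x$, and $H(b)=\sum_{i\ne k,l}p_ie^{\sqrt{-1}(2b_i-b_k-b_l)}$. By (3.2), (3.3) and the Cauchy–Schwarz inequality,
$$\big|2\,\mathbb E[\sin a_{kl}H(b)]\big|^2\le2D(k,l)\,\mathbb E\big[H(a)\overline{H(b)}\big].$$
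In the original variables,
$$\mathbb E\big[H(a)\overline{H(b)}\big]=\sum_{i,j}p_ip_j\big\langle e^{\sqrt{-1}(\theta_i+\theta_j-\theta_k-\theta_l)}\big\rangle G'(i,j).$$
By (L) and (G), this is at most $2\sum_{i,j}p_ip_jG(i,k)G(j,l)G(i,j)$. The terms with $i\neq j$ contribute order $N^{1/2}$, and those with $i=j$ contribute $O(1)$. Insert (3.1) and let $N\to\infty$. Both sides carry the factor $\sigma^{-8}$, which cancels. ∎

### 3.4. A priori estimate near the diagonal

**Lemma 3.3.** *For $M$ large enough and every site $z$, in the limit $\Lambda\uparrow\varepsilon\mathbb Z^3$,*
$$\operatorname{av}_{|y-z|\le1/M}D(y,z)\le CD(z,z)+Ce^{-cM}.$$

*Proof.* Below, $o(1)$ refers to $N\to\infty$ at fixed $\varepsilon$, $M$ and $\Lambda$.

*Step 1: moving a source.* Given rotators $k,j$ and a configuration $n$, let $\mathcal C$ be the set of rotators connected in $n$ to $k$, to $j$, or to an endpoint of a marked edge of $n$. Outside $\mathcal C$, the configuration $n$ consists of arbitrary plain edges, and $[\sin a_{kj}]_n$ factorizes over $\mathcal C$ and its complement. Let $p_{kj}(\mathcal C)$ be the total contribution to $D(k,j)$ in (3.3) of the configurations with a given $\mathcal C$.

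Let $S_{\mathcal C}(i,l)$ be the two-point function of the $J^0$-system with $\mathcal C$ deleted, set to $0$ if $i$ or $l$ lies in $\mathcal C$. Its block version is
$$S_{\mathcal C}(x,y)=\sigma^2N^{-3/2}\sum_{i\in x,\,l\in y}S_{\mathcal C}(i,l).$$
For large $\Lambda$ and $N$, the function $S_\emptyset$ obeys (2.4) at the points needed below, with modified constants.

Fix $i,j\in z$. Choose the following data:

- a site $y$ and a rotator $k\in y$;
- a set $\mathcal C\not\ni i$, and a configuration $n_{\mathcal C}$ on it that realizes $\mathcal C$ for the pair $k,j$;
- a rotator $k'\in y\setminus\mathcal C$;
- a plain configuration $\tilde n$ outside $\mathcal C$ that connects $i$ to $k'$.

Let $n^*$ be the union of $n_{\mathcal C}$, $\tilde n$ and one copy of the mass edge $kk'$. The data can be recovered from $n^*$, because exactly one marked edge meets the plain component of $i$. Also $c(n^*)=w_{kk'}c(n_{\mathcal C})c(\tilde n)$.

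Average over a common rotation of the angles outside $\mathcal C$, and use that the weight of $\tilde n$ is even in $a$. This gives
$$[\sin a_{ij}]_{n^*}=\tfrac12[\sin a_{kj}]_{n_{\mathcal C}}[\cos a_{ik'}]_{\tilde n}.$$
Since $2\cos a_e\cos b_e=\cos\theta_e+\cos\theta'_e$,
$$\sum_{\tilde n}c(\tilde n)[\cos a_{ik'}]^2_{\tilde n}=S_{\mathcal C}(i,k')\sum_{\tilde n}c(\tilde n)[1]^2_{\tilde n}.$$
All terms of (3.3) are nonnegative. Keeping only the configurations $n^*$, we obtain
$$D(i,j)\ge\tfrac14\sum_y\sum_{k,k'\in y}w_{kk'}\sum_{\mathcal C}p_{kj}(\mathcal C)S_{\mathcal C}(i,k').$$

Let $P_y$ be the positive measure on triples $(k,j,n)$, with $k\in y$ and $j\in z$, whose weights are $\sigma^2N^{-3/2}$ times the terms of $D(k,j)$ in (3.3). Its total mass is $D(y,z)+o(1)$. Sum over $i,j\in z$ and use $\beta+\beta'\ge M^2$ to get

$$
D(z,z)+o(1)\ge\frac{M^2}2\int P_y\big[S_{\mathcal C}(z,y)\big]\,dy .\tag{3.4}
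$$

*Step 2: the effect of deleting $\mathcal C$.* Put $L_{\mathcal C}(w)=\sigma^2N^{-1/2}|\mathcal C\cap w|$. Switch off the couplings that touch $\mathcal C$. By (L) and (G), this lowers $S_\emptyset(i,l)$ by at most
$$\sum J^0_{kk'}S_\emptyset(i,k')S_\emptyset(k,l),$$
where the sum runs over ordered pairs with $k$ or $k'$ in $\mathcal C$.

Now sum over $i\in x$ and $l\in y$. By exchangeability, $\sum_{i\in x}S_\emptyset(i,k')=\sigma^{-2}N^{1/2}S_\emptyset(x,w)$ for $k'\in w$. Also $\sum_{k'}J^0_{kk'}\le2$, the couplings $J^0$ join only equal or adjacent blocks, and $\sigma^{-4}=2\lambda\varepsilon^3$. Hence

$$
S_\emptyset(x,y)-S_{\mathcal C}(x,y)\le C\int L_{\mathcal C}(w)h(x-w)h(w-y)\,dw .\tag{3.5}
$$

The diagonal terms $i=l\in\mathcal C$ add only $L_{\mathcal C}(x)/N$, which is absorbed.

Let $|y-z|\le1/M$, and set
$$\omega=c_2M\big(h(\cdot-y)+h(\cdot-z)\big),\qquad Y=\int\omega L_{\mathcal C}.$$
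Choose $c_2$ so small that $\sup g*\omega\le t_0$. By scaling,

$$
\int\omega\le\frac CM,\qquad\int\omega\,(g^2*\omega)\le C,\qquad h^2*\omega\le\frac CM\,\omega .\tag{3.6}
$$

We have $h(z-w)h(w-y)\le2|y-z|_\varepsilon^{-1}\big(h(z-w)+h(w-y)\big)$. So (3.5) and (2.4) show that

$$
S_{\mathcal C}(z,y)\ge c/|y-z|_\varepsilon\qquad\text{whenever }Y\le cM .\tag{3.7}
$$

*Step 3: an exponential moment for $Y$.* Let $L(w)=\sigma^2N^{-1/2}\sum_{k\in w}\deg_n(k)$, where edges of all kinds are counted. Inserting $e^{\frac12\int\omega L}$ in (3.3) multiplies each coupling between blocks $w$ and $w'$ by
$$\exp\big(\tfrac12\sigma^2N^{-1/2}\varepsilon^3(\omega(w)+\omega(w'))\big).$$
As $N\to\infty$, this amounts to adding $\omega$ to both potentials. By (G),

$$
P_y\big[e^{\frac12\int\omega L}\big]\le2\big\langle e^{\int\omega|\phi|^2}\big\rangle^2G^\omega(y,z)+o(1).\tag{3.8}
$$

We next bound the left side from below. Every rotator of $\mathcal C$ other than $k,j$ has degree at least one. So $\mathcal C$ contributes at least $L_{\mathcal C}-o(1)$ to $L$.

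Given $k$, $j$ and $n_{\mathcal C}$, the remaining configuration has law proportional to $c(\tilde n)[1]^2_{\tilde n}$. The mean multiplicity of a plain edge $ll'$ is then $4J^0_{ll'}S_{\mathcal C}(l,l')$. Inside a block, $J^0=N^{-1}(1+o(1))$. So the conditional mean of the contribution of $\tilde n$ to $\frac12L(w)$ is at least $2S_{\mathcal C}(w,w)-o(1)$.

Apply Jensen's inequality conditionally, then (3.5) and the last bound in (3.6). For large $M$,
$$P_y\big[e^{\frac12\int\omega L}\big]\ge P_y\big[e^{Y/4}\big]\exp\Big(2\int\omega(w)S_M(w,w)\,dw-o(1)\Big),$$
where $S_M$ is taken in $\Lambda$.

By convexity, Lemma 2.3, (2.6) and (3.6),
$$\log\big\langle e^{\int\omega|\phi|^2}\big\rangle-\int\omega(w)S_M(w,w)\,dw\le\int\omega(w)\big(G^\omega-S_M\big)(w,w)\,dw\le C .$$
Together with (3.8), this gives $P_y[e^{Y/4}]\le Cg(y-z)$ for large $N$.

*Step 4.* Markov's inequality now gives $P_y[Y\le cM]\ge D(y,z)-Ce^{-cM}g(y-z)-o(1)$. Insert this and (3.7) in (3.4), and let $N\to\infty$:
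$$D(z,z)\ge cM^2\int_{|y-z|\le1/M}\frac{D(y,z)}{|y-z|_\varepsilon}\,dy-CMe^{-cM}.$$
The lemma follows. ∎

### 3.5. Conclusion of the argument

*Proof of Theorem 3.1.* Cut $Q$ into cells of side $1/(4M)$. For cells $s_0,s$, put
$$d(s)=\operatorname{av}_{z\in s}D(z,z)+e^{-cM},\qquad r(s_0,s)=\operatorname{av}_{s_0\times s}\frac DG\in[0,2].$$
If $s'$ equals $s$ or shares a face with it, Lemma 3.3 gives $\operatorname{av}_{s'\times s}D\le Cd(s)$. In particular, $r(s_0,s_0)\le C\kappa^{-1}d(s_0)^{1/2}$.

Apply Lemma 3.2 with $p(x)=\mathbf 1_{s_0}(x)/\big(|s_0|G(x,y)G(x,z)\big)$. Since $\operatorname{av}_{s_0\times s_0}G\le CM$,
$$\Big|\operatorname{av}_{x\in s_0}\Big(\frac{G'}G(x,z)-\frac{G'}G(x,y)\Big)\Big|^2\le C\kappa^{-2}M\,D(y,z).$$
Take real parts and average over $y\in s'$ and $z\in s$. This gives
$$|r(s_0,s)-r(s_0,s')|\le C\kappa^{-1}\big(Md(s)\big)^{1/2}.$$

Join $s_0$ to $s$ by changing one coordinate at a time. If $s_0$ and $s$ are independent and uniform, each of the three segments lies in a uniformly distributed row of $4M\ell$ cells. Hence
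$$\operatorname{av}_{Q\times Q}\frac DG\le C\kappa^{-1}M^{3/2}\ell\,(\operatorname{av}_sd(s))^{1/2}.$$
Finally, $G\le C$ when $|x-y|\ge1$, and the pairs with $|x-y|<1$ contribute at most $C\ell^{-3}$ to $\operatorname{av}D$. ∎

## 4. Long-range order in a finite region

### 4.1. Main result

Let $\mu\ge-M_0^2$. For a bounded set $\mathcal D$, let $G_{\mu,\mathcal D}$ correspond to the potential equal to $\mu$ on $\mathcal D$ and to $-M_0^2$ elsewhere. We write $G_{\mu,R}$ when $\mathcal D$ is the Euclidean ball $B(0,R)$. Throughout this section $\mu\le\bar\mu-1$, and $\ell$ is a power of $2$.

**Theorem 4.1.** *Suppose that $m(\mu)>0$, and let $\delta\in(0,1)$. For all large $\ell$,*
$$G_{\mu+\delta,\,201\ell}(0,y)\ge(1-\delta)\,m(\mu)^2\qquad\text{for all }|y|_\infty\le\ell .$$

We need a finite-range form of (R). If a plane lies at distance $d$ from the origin, then some ball symmetric about it lies between $B(0,R)$ and $B(0,R+2d)$. So (G) and five reflections give

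$$
G_{\mu,R+10|y'|}(0,y)\ge G_{\mu,R}(0,y')\qquad\text{if }|y|_1\le|y'|_\infty .\tag{4.1}
$$

### 4.2. Influence of the surroundings

**Lemma 4.2.** *Let $\delta\in(0,1)$. For all large $\ell$, and then all large $R\in\ell\mathbb N$, the following holds. Let $\mathcal Q$ be a cube of side $R$, tiled by cubes $Q$ of side $\ell$. If $u\le\bar\mu$ everywhere and $u\le\mu$ on $\mathcal Q$, then*
$$\operatorname{av}_{Q}\operatorname{av}_{Q\times Q}\big(G_u-G_{\mu+\delta,\mathcal Q}\big)_+\le\delta .$$
*The same holds on all large tori.*

*Proof.* Let $\mathcal W$ be the shell of width $\sqrt R$ around $\mathcal Q$. Let $G^{s,r}$ correspond to the potential equal to $\mu+s$ on $\mathcal Q$, to $r$ on $\mathcal W$, and to $\bar\mu$ elsewhere. Put $D_s=G^{s,\bar\mu}-G^{s,-M_0^2}$. Compute the mixed increment of $\log Z$ in $(s,r)$ in two ways. By (2.6),
$$\int_0^\delta\!\!\int_{\mathcal Q}D_s(z,z)\,dz\,ds=\int_{-M_0^2}^{\bar\mu}\int_{\mathcal W}\big(G^{\delta,r}-G^{0,r}\big)(w,w)\,dw\,dr\le CR^{5/2}.$$
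So $\operatorname{av}_{\mathcal Q}D_s(z,z)\le C\delta^{-1}R^{-1/2}$ for some $s\in[0,\delta]$.

On each $Q\times Q$ we have $G^{s,\bar\mu}\ge S_{M_0}\ge\kappa(\ell)>0$. Apply Theorem 3.1 with $t=0$, choosing first $\ell$, then $M$, then $R$ large. This gives $\operatorname{av}_Q\operatorname{av}_{Q\times Q}D_s\le\delta/2$.

By (2.3) and (2.4), $G_{\mu+s,\mathcal Q}(w,x)$ is at most $CR^3e^{-c\operatorname{dist}(w,\mathcal Q)}$ for $x\in\mathcal Q$ and $w\notin\mathcal Q\cup\mathcal W$. A second use of (2.3) gives
$$G^{s,-M_0^2}\le G_{\mu+s,\mathcal Q}+Ce^{-c\sqrt R}\qquad\text{on }\mathcal Q\times\mathcal Q .$$
Since $G_u\le G^{s,\bar\mu}$, the lemma follows. Only the bounds of Section 2 were used here and in Section 3, so the proof also applies on a large torus. ∎

### 4.3. Concentration of block averages

**Lemma 4.3.** *Let $u$ and $u+1$ be admissible. Let $Q$ be a cube of side $\ell$ with $G_u\ge\kappa$ on $Q\times Q$, and let $\mathcal D\supset Q$ be bounded. If $B,B'\subset Q$ are cubes of side $\ell/2$ and $\ell$ is large, then*
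$$\operatorname{av}_{s\in[0,\ell^{-1/2}]}\operatorname{Var}_{u+s\mathbf 1_{\mathcal D}}\big(\phi_B\bar\phi_{B'}\big)\le C_\kappa\,\ell^{-1/20}.$$

*Proof.* Let $U=\phi_B\bar\phi_{B'}$. Write $\langle\cdot\rangle_{s,\zeta}$ for the state $\langle\cdot\rangle_{u+s\mathbf 1_{\mathcal D}}$ tilted by $e^{t_0\operatorname{Re}(\zeta U)}$. We compare $\langle\cdot\rangle_{s,1}$ with $\langle\cdot\rangle_{s,\zeta}$ for $\zeta\in\{0,-i\}$. The function
$$F(s)=\log\big\langle e^{t_0\operatorname{Re}U}\big\rangle_{s,0}-\log\big\langle e^{t_0\operatorname{Re}(\zeta U)}\big\rangle_{s,0}$$
is bounded by Lemma 2.3, and $F'(s)=\int_{\mathcal D}D(z,z)\,dz$. Therefore
$$\operatorname{av}_s\operatorname{av}_QD(z,z)\le C\ell^{-5/2}.$$

Choose $M$ of order $\log\ell$, with $e^{-cM}\le\ell^{-3}$. Theorem 3.1 gives $\operatorname{av}_s\operatorname{av}_{Q\times Q}D\le C_\kappa\ell^{-1/5}$. Since $|G'|\le G$, we have $|G-G'|^2\le2GD$. Hence
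$$\operatorname{av}_s\big|\langle U\rangle_{s,1}-\langle U\rangle_{s,\zeta}\big|\le C_\kappa\ell^{-1/10}.$$
By the triangle inequality, the same bound holds for $\langle U\rangle_{s,-i}-\langle U\rangle_{s,0}$.

Let $Y$ be $\operatorname{Re}U$ or $\operatorname{Im}U$, centred under $\langle\cdot\rangle_{s,0}$. Tilting by $e^{t_0Y}$ shifts its mean by
$$\frac{\langle Y(e^{t_0Y}-1)\rangle}{\langle e^{t_0Y}\rangle}\ge c\,\langle Y^2\wedge|Y|\rangle\ge c\,\langle Y^2\rangle^2 .$$
The last step uses the Cauchy–Schwarz inequality and the bounded moments of $Y$. We have just bounded this shift in both cases. ∎

**Corollary 4.4.** *Let $u$ and $u+1$ be admissible. Let $B_0,\dots,B_n$ be cubes of side $\ell/2$. Suppose that each $B_j\cup B_{j+1}$ lies in a cube $Q_j\subset\mathcal D$ of side $\ell$, with $G_u\ge\kappa$ on $Q_j\times Q_j$. Then*
$$\langle\phi_{B_0}\bar\phi_{B_n}\rangle_{u+\ell^{-1/2}\mathbf 1_{\mathcal D}}\ge\big(1-C_\kappa n^2\ell^{-1/20}\big)\big(\langle|\phi_{B_0}|^2\rangle_u\langle|\phi_{B_n}|^2\rangle_u\big)^{1/2}.$$

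*Proof.* Choose $s\le\ell^{-1/2}$ such that the variances $v_j$ of $\phi_{B_j}\bar\phi_{B_{j+1}}$ under $\langle\cdot\rangle_{u+s\mathbf 1_{\mathcal D}}$ have sum at most $C_\kappa n\ell^{-1/20}$. In this state, (G) gives
$$\langle\phi_{B_j}\bar\phi_{B_{j+1}}\rangle^2=\langle|\phi_{B_j}|^2|\phi_{B_{j+1}}|^2\rangle-v_j\ge\langle|\phi_{B_j}|^2\rangle\langle|\phi_{B_{j+1}}|^2\rangle-v_j .$$
Let $X_j$ be $\phi_{B_j}$ normalized in $L^2$. The inner products of the $X_j$ are nonnegative, so $\|X_j-X_{j+1}\|^2\le2v_j/\kappa^2$. Hence $\|X_0-X_n\|^2\le C_\kappa n^2\ell^{-1/20}$. Monotonicity in $s$ concludes the proof. ∎

### 4.4. Conclusion: proof of Theorem 4.1

Let $\mathcal P(R,\ell,\mu,\kappa)$ be the statement that $G_{\mu,R}(0,y)\ge\kappa$ for all $|y|_\infty\le\ell$ and all small $\varepsilon$.

*Initial scale.* Fix $\ell_0$ and $\delta'>0$. Apply Lemma 4.2 with $u\equiv\mu$ and a side $\ell\gg\ell_0$, and use (2.1). The average of $G_{\mu+\delta',\mathcal Q}$ over some $Q\times Q$ is then at least $m(\mu)^2-2\delta'$.

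The pairs with $|x-x'|_\infty<3\ell_0$ contribute at most $C(\ell_0/\ell)^3$ to this average. So some pair at larger distance satisfies $G_{\mu+\delta',\mathcal Q}(x,x')\ge m(\mu)^2-3\delta'$. By translation, (G) and (4.1), the statement $\mathcal P(R_0,\ell_0,\mu+\delta',m(\mu)^2-3\delta')$ holds for some finite $R_0$.

*Doubling the scale.* Assume $\mathcal P(R,\ell,\mu',\kappa)$. By translation and (G), $G_{\mu',R+10\ell}(x,y)\ge\kappa$ whenever $|x|\le10\ell$ and $|x-y|_\infty\le\ell$.

Apply Corollary 4.4 to $B_j=[0,\ell/2)^3+j\frac\ell2e_1$, $0\le j\le16$, with $\mathcal D=B(0,R+10\ell)$. We find $x\in B_0$ and $x'\in B_{16}$ such that
$$G_{\mu'+\ell^{-1/2},\,R+10\ell}(x,x')\ge\kappa-C_\kappa\ell^{-1/20}.$$
Here $|x'-x|_\infty\ge7\ell$ and $|x'-x|\le9\ell$. Translating and using (4.1), we obtain
$$\mathcal P\big(R+200\ell,\ 2\ell,\ \mu'+\ell^{-1/2},\ \kappa-C_\kappa\ell^{-1/20}\big).$$

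*Iteration.* The constant $C_\kappa$ is uniform for $\kappa\ge m(\mu)^2/2$, and it does not depend on $R$. Along $\ell_k=2^k\ell_0$, the losses in $\mu'$ and in $\kappa$ are summable. Their sums are as small as we like if $\ell_0$ is large. The radii satisfy $R_k\le R_0+200\ell_k$, which is at most $201\ell_k$ for large $k$. Taking $\delta'$ small gives the theorem. ∎

## 5. Condensation in the trap: proof of Theorem 1.1

### 5.1. Proof of (i)

Proposition 2.2(i) shows that $m$ is finite. By (2.4), $\mu_c\ge-(M_0-1)^2$.

Take $\bar\mu\ge\mu_1+1$. By positive definiteness and translation invariance, Proposition 2.2(ii) gives $\operatorname{av}_{Q\times Q}G^{\mathbb T}_{\mu_1}>1$ for every cube $Q$. Apply Lemma 4.2 on $\mathbb T$ with $\delta=\frac12$. As $\mathbb T$ grows,
$$G^{\mathbb T}_{\mu_1+1/2,\mathcal Q}\to G_{\mu_1+1/2,\mathcal Q}\le G_{\mu_1+1/2}.$$
By (2.1), $m(\mu_1+\frac12)^2\ge\frac12$. Hence $\mu_c<\infty$.

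### 5.2. Proof of (ii)

Set $u_\alpha=\mu-V(\alpha\,\cdot)$ and $u^\flat=\max(u_\alpha,-M_0^2)$, and take $\bar\mu\ge\mu-\min V+2$. We work on the lattice, extending fields by constants on cells. Limits are taken first in $\varepsilon$ and then in $\alpha$. The bounds pass to $\nu_\alpha$ by convergence of moments.

The function $m$ is monotone and the level sets of $V$ are null. Hence

$$
m(\mu-V(x)+\delta)\to\psi(x)\quad\text{as }\delta\to0,\ \text{ for almost every }x .\tag{5.1}
$$

*Step 1: localization.* Let $A=\{\mu-V\ge-(M_0-1)^2\}$. This compact set contains the support of $\psi$. For $u=u_\alpha$ or $u=u^\flat$, (2.3) and (G) give

$$
G_u\le S_{M_0-1}+C\,S_{M_0-1}\mathbf 1_{A/\alpha}G_u .\tag{5.2}
$$

Let $P$ be the indicator of a cube containing a neighbourhood of $A$. By (5.2), (2.4) and Schur's test,
$$\|(1-P)\gamma_\alpha\|\le C\alpha^3+Ce^{-c/\alpha}\|\gamma_\alpha\|.$$
So $\|\gamma_\alpha-P\gamma_\alpha P\|\to0$, provided that $\|P\gamma_\alpha P\|$ stays bounded.

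The function $u^\flat-u_\alpha$ grows polynomially and is supported at distance at least $c/\alpha$ from $A/\alpha$. Hence (2.3) and (5.2) also give

$$
0\le G_{u^\flat}-G_{u_\alpha}\le Ce^{-c/\alpha}\qquad\text{on }(A/\alpha)\times(A/\alpha).\tag{5.3}
$$

*Step 2: upper bound.* Let $G=G_{u_\alpha}$. The kernel $G^2$ (pointwise square) is positive semidefinite, so
$$\int_{Q\times Q'}G^2\le\Big(\int_{Q\times Q}G^2\int_{Q'\times Q'}G^2\Big)^{1/2}.$$
Cover the dilated support of $P$ by cubes $\mathcal Q$ of side $R$, tiled by cubes $Q$ of side $\ell$. The Hilbert–Schmidt norm then satisfies
$$\|P\gamma_\alpha P\|_{\rm HS}\le\alpha^3\sum_Q|Q|\big(\operatorname{av}_{Q\times Q}G^2\big)^{1/2}.$$

Fix $\delta>0$. For small $\alpha$, on each $\mathcal Q$ we have $u^\flat\le\mu'\le u^\flat+2\delta$ for some $\mu'$ in a fixed finite set. Also
$$G^2\le G_{\mu'+\delta}^2+Cg\,\big(G-G_{\mu'+\delta,\mathcal Q}\big)_+ .$$
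Choose $\ell$ and then $R$ large, independently of $\alpha$. The pairs at distance less than $1$ contribute $O(\ell^{-3})$. So Lemma 4.2 and (2.1) give
$$\operatorname{av}_{Q\subset\mathcal Q}\operatorname{av}_{Q\times Q}G^2\le m(\mu'+\delta)^4+C\delta .$$
Apply Jensen's inequality, and let $\alpha\to0$ and then $\delta\to0$. By (5.1),

$$
\limsup\|P\gamma_\alpha P\|_{\rm HS}\le\int\psi^2 .\tag{5.4}
$$

*Step 3: lower bound.* Suppose that the open connected set $\mathcal O=\{\mu-V>\mu_c\}$ is not empty. Fix a compact connected set $\mathcal K\subset\mathcal O$. Choose $\delta>0$ such that $\mu-V>\mu_c+6\delta$ near $\mathcal K$. Choose $r>0$ so small that this holds within distance $2000r$ of $\mathcal K$, and that $V$ varies there by less than $\delta$ over distances up to $1000r$.

Let $\ell$ be the power of $2$ in $[r/\alpha,2r/\alpha)$, and put $\tilde u=\max(u_\alpha-\delta,-M_0^2)$. Suppose that $\alpha x$ is within distance $20r$ of $\mathcal K$. Pick $\mu'\in\delta\mathbb Z$ with $u_\alpha(x)-4\delta\le\mu'\le u_\alpha(x)-3\delta$. Then $\tilde u\ge\mu'+\delta$ on $B(x,201\ell)$.

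Only finitely many values of $\mu'$ occur. So, for small $\alpha$, Theorem 4.1 and (G) give

$$
G_{\tilde u}(x,y)\ge(1-\delta)\,m\big(u_\alpha(x)-4\delta\big)^2\ge\kappa>0\qquad\text{for }|x-y|_\infty\le\ell .\tag{5.5}
$$

Consider the cubes $B$ of a grid of side $\ell/2$ that meet $\mathcal K/\alpha$, and put $m_B=\inf_Bm(u_\alpha-4\delta)$. Any two of them are joined by a chain as in Corollary 4.4, of length bounded independently of $\alpha$. Take $\mathcal D$ to be the union of the cubes $Q_j$. Since $\ell^{-1/2}\le\delta$, we have $\tilde u+\ell^{-1/2}\mathbf 1_{\mathcal D}\le u^\flat$. Therefore, by (5.3),
$$\langle\phi_B\bar\phi_{B'}\rangle_{u_\alpha}\ge(1-\delta-o(1))\,m_Bm_{B'} .$$

The kernel of $\gamma_\alpha$ is nonnegative, and $\psi\ge m_B$ on $\alpha B$. Hence
$$\liminf(\psi,\gamma_\alpha\psi)\ge(1-\delta)\Big(\int_{\mathcal K}m(\mu-V-5\delta)^2\Big)^2 .$$
Let $\delta\to0$ and $\mathcal K\uparrow\mathcal O$. By (5.1),

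$$
\liminf(\psi,\gamma_\alpha\psi)\ge\Big(\int\psi^2\Big)^2.\tag{5.6}
$$

This is trivially true if $\mathcal O$ is empty.

*Step 4.* By (5.4) and (5.6),
$$\big\|P\gamma_\alpha P-|\psi\rangle\langle\psi|\big\|_{\rm HS}^2=\|P\gamma_\alpha P\|_{\rm HS}^2-2(\psi,\gamma_\alpha\psi)+\Big(\int\psi^2\Big)^2\to0 .$$
With Step 1, this proves (ii).

### 5.3. Proof of (iii)

If $\mathcal O$ is empty, the claim follows from (ii). Otherwise, take a cube $B$ as in Step 3, and a cube $Q\supset B$ of side $\ell$. Let $f_\alpha$ be the normalized indicator of $\alpha B$, and put $X=\phi_B=\Phi_\alpha(f_\alpha)$. The functions $f_\alpha$ are bounded in $L^2$, and $(\psi,f_\alpha)$ is bounded below. By (ii),
$$\langle|X|^2\rangle_{u_\alpha}=(\psi,f_\alpha)^2+o(1).$$

By (G), (5.5) and Lemma 4.3 with $B'=B$, there is $s\le\ell^{-1/2}$ such that
$$\langle|X|^4\rangle_{u_\alpha}\le\langle|X|^4\rangle_{u^\flat+s\mathbf 1_Q}\le\langle|X|^2\rangle^2_{u^\flat+s\mathbf 1_Q}+o(1).$$
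Bound the right side using (5.3) and (ii) at chemical potential $\mu+\delta'$, and let $\delta'\to0$. By (5.1), $\langle|X|^4\rangle_{u_\alpha}\le(\psi,f_\alpha)^4+o(1)$. Thus $|X|-(\psi,f_\alpha)\to0$ in $L^2$. The phase of $X$ is uniform, by the $U(1)$ symmetry.

Finally, let $f$ be a real test function. The function $f-\frac{(\psi,f)}{(\psi,f_\alpha)}f_\alpha$ is orthogonal to $\psi$ and bounded in $L^2$. So (ii) gives
$$\Phi_\alpha(f)-(\psi,f)\frac X{(\psi,f_\alpha)}\to0\quad\text{in }L^2 .$$
This proves (iii). ∎

## Appendix A. About the two-point function on the torus

We prove Proposition 2.2 with a localized version of the first skeleton inequality of [BFS]. In this appendix the constants do not depend on $\bar\mu$. On a large torus, write
$$G=G_\mu^{\mathbb T}(0,\cdot),\qquad S=S_M^{\mathbb T}(0,\cdot),\qquad k=\operatorname{av}_{\mathbb T}G,\qquad\beta=\mu+M^2 .$$
Assume that $M^2/2\le\beta\le bM^2$. The infrared bound [FSS] states that $0\le\hat G(p)\le1/(-\hat\Delta_\varepsilon(p))$ for $p\ne0$. With (2.4) and $\hat S\geq0$, it gives

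$$
G(0)\le k+\mathsf C(0)+C,\qquad\beta\sup S*G\le B:=Cb(k+M).\tag{A.1}
$$

By (2.3), we deduce that $G\le S+B$, and that $G_{\mu-\lambda L}\le G_{-M^2-\lambda L}+B$ for every $L\ge0$.

### A.1. The massive walk in the field of the full model

Define
$$W[F]=\int_0^\infty E_0\big[e^{-(a_\varepsilon+M^2)T}z_\mu(L)F\big]dT,\qquad\Gamma(x)=W[\delta_x(X_T)]\le S(x),\qquad\chi=W[1].$$
Splitting the walk as in Section 2.1 gives

$$
W[L(y)\delta_x(X_T)]\le\Gamma(y)S(x-y).\tag{A.2}
$$

By (L) and (G),

$$
G_{\mu-\lambda L}(x,x')\ge G(x-x')-\lambda\int L(y)G(x-y)G(y-x')\,dy .\tag{A.3}
$$

Next,
$$\log\frac{z_{-M^2}(L)}{z_\mu(L)}=\lambda\int_0^1\!\!\int L(y)\big(G_{\mu-s\lambda L}-G_{-M^2-s\lambda L}\big)(y,y)\,dy\,ds\le\lambda BT .$$
Therefore $\Gamma\ge S-\lambda B\,S*S$.

The splitting that proves (2.3) is the identity

$$
G(x)=\Gamma(x)+\beta W\big[G_{\mu-\lambda L}(X_T,x)\big].\tag{A.4}
$$

At $x=0$, (A.2) and (A.3) give $G(0)\ge\Gamma(0)+\beta\int\Gamma G-\lambda\beta(\int SG)^2$. Put $E=B/M+B^2/M^2$. Since $\int S\le C/M^2$ and $\int S^2\le C/M$, we obtain

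$$
\Gamma(0)\ge S(0)-CE,\qquad G(0)\ge S(0)+\beta\int SG-CE .\tag{A.5}
$$

### A.2. Proof of Proposition 2.2(ii)

Take $\beta=bM^2$, and suppose that $k\le1$. Then $E\le C_b$, and $\int SG\ge\int S^2\ge c/M$. By (A.5) and (2.5),
$$G(0)\ge\mathsf C(0)+(cb-C)M-C_b .$$
For $b$ large and then $M$ large, this contradicts (A.1). So $\mu_1=(b-1)M^2$ has the required property.

### A.3. Proof of Proposition 2.2(i)

Integrate the $T$-derivative of $E_0[e^{-(a_\varepsilon+M^2)T}z_\mu(L)]$ over $(0,\infty)$. This gives
$$1=W\big[a_\varepsilon+M^2+\lambda G_{\mu-\lambda L}(X_T,X_T)+\lambda L(X_T)\big].$$
By (A.2) and (A.3),
$$W\big[G_{\mu-\lambda L}(X_T,X_T)\big]\ge\chi\Big(G(0)-\lambda\int G^2S\Big).$$

For the last term, split the walk at an earlier visit to its endpoint. This leaves an initial piece $L$ followed by a loop $L'$, and
$$z_\mu(L+L')\ge z_\mu(L)z_\mu(L')\Big(1-\lambda\int LL'\Big).$$
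Using (A.2) for both pieces, we get $W[L(X_T)]\ge\chi\big(\Gamma(0)-\lambda\int S^3\big)$.

Combine these bounds with (A.5), $G\le S+B$, (2.5) and the definition of $a_\varepsilon$. The divergent terms cancel, and

$$
\chi^{-1}\ge M^2+\lambda\beta\int SG-CM-CE .\tag{A.6}
$$

On the other hand, integrating (A.4) in $x$ gives $\chi^{-1}\le\beta+1/(k|\mathbb T|)$. By Parseval's identity, $\int SG\ge k\int S\ge ck/M^2$.

Suppose now that $k>k_0$ at $\mu=\bar\mu$, where $k_0$ is large. At $\mu=-M_0^2$ we have $k\le C/|\mathbb T|$. By continuity, $k=k_0$ for some $\mu\in[-M_0^2,\bar\mu]$. Take $M=k_0^{3/4}$ and $b=2$, so that $E\le Ck_0^{1/2}$. Then (A.6) yields
$$\bar\mu+1\ge ck_0-Ck_0^{3/4},$$
which is false for large $k_0$.

Hence $k\le k_0(\bar\mu)$ at $\mu=\bar\mu$. The bound $G\le S+B$, for one fixed large $M$, now gives $G^{\mathbb T}_{\bar\mu}\le C(\bar\mu)\,g$. By (G), the same bound holds for every $u\le\bar\mu$ and in every Dirichlet domain. ∎
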